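\documentclass[11pt]{amsart}
\usepackage{amsmath, amsfonts, amsthm, amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\MT}{\mathbf{MT}}
\newcommand{\kb}{\bar\kappa}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Comm}{Comm}
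\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator*{\hocolim}{hocolim}

\renewcommand{\bold}[1]{\medskip \noindent {\bf #1 }\nopagebreak}

\begin{document}

\title{The homology of the abstract commensurator of a surface group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We compute the integral homology of the orientation-preserving abstract commensurator of a closed hyperbolic surface group. Its plus construction is an explicit infinite loop space, assembled from the rationalized Madsen--Weiss space, the $K$-theory of finite fields, and the stable homotopy of the automorphism groups of the finite simple groups. The commutator subgroup is simple, and its rational cohomology is the polynomial ring on the Euler class and the normalized Miller--Morita--Mumford classes.
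\end{abstract}

\section{Introduction}

\bold{Overview.} In this paper we determine the homology, in all degrees and with integer coefficients, of the group of orientation-preserving commensurations of a closed hyperbolic surface group. Rationally, the answer is an analog of the Mumford conjecture. The torsion is governed by the algebraic $K$-theory of finite groups. We also find all normal subgroups of this commensurator.

\bold{Background.} The {\em abstract commensurator} $\Comm(\Gamma)$ of a group $\Gamma$ consists of the isomorphisms between finite-index subgroups of $\Gamma$, taken up to restriction to smaller finite-index subgroups.

For many arithmetic groups, $\Comm(\Gamma)$ is virtually the group of $\Q$-points of an algebraic group. In the semisimple case this comes from the rigidity theorems of Mostow, Prasad and Margulis. Studenmund proved it for solvable $S$-arithmetic groups over $\Q$ \cite{stu13} and for lattices in simply-connected solvable Lie groups \cite{stu15}. Such a description opens the way to homology. For instance, Borel and Yang \cite{by} computed the real cohomology of $\mathbf G(\Q)$ for simply-connected simple groups $\mathbf G$, and Quillen's localization sequence \cite{q1} shows how the finite fields contribute to the stable homology of $\Comm(\Z^n)=\GL_n(\Q)$.

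These tools are lost when the commensurator is not linear, as happens for the lamplighter group \cite{stu13} and for lattices in $\PSL_2(\R)$ \cite{stu15}. We treat the cocompact lattices in $\PSL_2(\R)$. They are all abstractly commensurable, so we let $\Gamma$ be the fundamental group of a closed surface of genus two. The group $\Comm(\Gamma)$ acts on the circle $\partial\Gamma$. Throughout, we write
\[
G=\Comm^+(\Gamma), \qquad G'=[G,G],
\]
where $\Comm^+(\Gamma)$ is the orientation-preserving subgroup, of index two.

The group $G$ is the universal commensurability modular group of Biswas, Nag and Sullivan \cite{bns}. Odden \cite{odden} identified it with a mapping class group of the universal hyperbolic solenoid. It contains the mapping class group of a pointed closed surface of every genus $g\geq 2$. It is not finitely generated \cite{bb}, and it has finitely generated subgroups that are not residually finite \cite{brs}. We know of no earlier computation of its homology in any degree greater than one.

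\bold{Main result.} Let $\cS$ be the set of isomorphism classes of finite simple groups, including those of prime order, and let $\Z^{(\cS)}$ be the free abelian group on $\cS$. Define
\[
A=\ker\left(\Z^{(\cS)}\to\Q^*_{>0},\ S\mapsto |S|\right).
\]
This is a free abelian group with one generator for each nonabelian finite simple group. Consider the spectrum
\[
\bK=\bigvee_{p\text{ prime}}\bK(\F_p)\ \vee\bigvee_{S\text{ nonabelian}}\Sigma^\infty B\Aut(S)_+ ,
\]
where $\bK(\F_p)$ is the connective algebraic $K$-theory spectrum of $\F_p$. Let $W$ be the universal cover of $\Omega^\infty\Sigma\bK$. For $j\geq1$ we have
\begin{equation}\label{piW}
\pi_{j+1}(W)=\bigoplus_pK_j(\F_p)\ \oplus\bigoplus_{S\text{ nonabelian}}\pi_j^s\left(B\Aut(S)_+\right).
\end{equation}
A map is {\em acyclic} if it induces an isomorphism on homology with every local system of coefficients on its target. The target is then a plus construction of the source.

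\begin{theorem}\label{mainthm}
There is an acyclic map
\[
BG\longrightarrow B\SO(2)\times\prod_{i\geq1}K(\Q,2i)\times BA\times W .
\]
\end{theorem}

The map to $B\SO(2)$ classifies the Euler class $e$ of the action on the circle. The map to $K(\Q,2i)$ classifies a class $\kb_i$. On the pointed mapping class group of genus $g$, this class restricts to $\kappa_i/(g-1)$, where $\kappa_i$ is the $i$th Miller--Morita--Mumford class.

\bold{Explicit description of homology.} The groups in (\ref{piW}) are torsion, so $W$ is rationally trivial. Theorem \ref{mainthm} therefore has the following consequences.

\begin{corollary}\label{maincor}
The abelianization of $G$ is isomorphic to $A$, and there are isomorphisms
\begin{align*}
H^*(G';\Q)&\cong\Q[e,\kb_1,\kb_2,\dotsc],\\
H_*(G;\Q)&\cong H_*(G';\Q)\otimes{\textstyle\bigwedge^*}(A\otimes\Q),\\
H_2(G';\Z)&\cong\Z\oplus\Q\oplus\bigoplus_p\F_p^*\oplus\bigoplus_{S\text{ nonabelian}}\left(\Z/2\Z\oplus\Out(S)^{\mathrm{ab}}\right).
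\end{align*}
\end{corollary}

\begin{remark}
The first ring is the stable rational cohomology of the mapping class group of a pointed surface, as computed by Madsen and Weiss \cite{mw}. Thus this stable cohomology is realized, in all degrees at once, by a single countable group of homeomorphisms of the circle. The third formula is parallel to Tate's formula $K_2(\Q)\cong\Z/2\Z\oplus\bigoplus_p\F_p^*$. Here the nonabelian finite simple groups behave like additional primes.
\end{remark}

\bold{Normal subgroups.} Our second theorem shows that the group $G'$ of Corollary \ref{maincor} is simple.

\begin{theorem}\label{normalthm}
The group $G'$ is simple, and it is contained in every nontrivial normal subgroup of $G$. It is generated by the conjugates of the groups $\Aut^+(U)$, where $U$ ranges over the finite-index subgroups of $\Gamma$.
\end{theorem}

\begin{remark}
For a free group $F$, Barnea, Ershov, Le Boudec, Reid, Vannacci and Weigel \cite{six} proved that the automorphism groups of finite-index subgroups generate a simple subgroup of $\Comm(F)$. They showed that this subgroup has infinite index, and that the corresponding index is infinite for surface groups too. Le Boudec \cite{leboudec} then defined a homomorphism $\Comm(\Lambda)\to\Z^{(\cS)}$ for every group $\Lambda$, and used it to identify the quotient in the free case. Our proof of Theorem \ref{normalthm} adapts their ideas to surfaces. It is independent of the proof of Theorem \ref{mainthm}.
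\end{remark}

\bold{Method.} We express $BG$ as a homotopy colimit of moduli spaces of surfaces with a finite regular cover. The indexing category is a version of Quillen's $Q$-construction for direct products of finite simple groups. The reduction to these groups follows an idea of Stein \cite{stein} from the theory of Thompson's groups, and we use the rank filtration of Quillen \cite{q2} to work with finitely many of them at a time.

In large genus, the homology of each moduli space is that of an infinite loop space, by theorems of Dunfield--Thurston \cite{dt}, Putman \cite{putman} and Galatius--Randal-Williams \cite{grw}. The main point is then the following. Passing to an independent $p$-fold cover is homotopic to the identity on the indexing category, but it acts on the infinite loop spaces as multiplication by $p$. Hence only their rationalization survives in the colimit. The outcome is similar in spirit to the computation of the homology of the Higman--Thompson groups by Szymik and Wahl \cite{sw}.

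\begin{remark}
We do not compute the homology of $\Comm(F)$. Our method would require an analog of Theorem \ref{stable} for $\Aut(F_n)$.
\end{remark}

\section{Background and definitions}\label{backgroundsec}

Conjugation embeds $\Gamma$ in $G$. If $\phi$ is an isomorphism between finite-index subgroups of $\Gamma$, with class $[\phi]$, then
\begin{equation}\label{conj}
[\phi]\,\gamma\,[\phi]^{-1}=\phi(\gamma)
\end{equation}
for all $\gamma$ in the domain of $\phi$. Call a subgroup of $G$ {\em basic} if it is conjugate to a finite-index subgroup of $\Gamma$. A basic subgroup $U$ is a surface group, oriented by its action on the circle. Its {\em level} $n(U)$ is its genus minus one. If $V\leq U$ has finite index, then $V$ is basic and $n(V)=[U:V]\,n(U)$. Every positive integer occurs as a level.

\begin{lemma}\label{basic}
Let $U$ and $U'$ be basic subgroups.
\begin{enumerate}
\item Some finite-index subgroup is subnormal in both $U$ and $U'$.
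\item Every orientation-preserving isomorphism $U\to U'$ is conjugation by a unique element of $G$.
\end{enumerate}
\end{lemma}
\begin{proof}
The groups $U$ and $U'$ are commensurable by (\ref{conj}). Let $U_1$ be the normal core of $U\cap U'$ in $U$, and let $V$ be the normal core of $U_1$ in $U'$. Then $V\lhd U'$ and $V\lhd U_1\lhd U$, which proves (1). For (2) we may assume $U,U'\leq\Gamma$. Existence follows from (\ref{conj}). So does uniqueness, since (\ref{conj}) shows that only the identity centralizes a finite-index subgroup of $\Gamma$.
\end{proof}

Thus basic subgroups of the same level are conjugate, and the normalizer of $U$ in $G$ is $\Aut^+(U)$. This is the mapping class group of a closed surface with a marked point \cite{fm}. Its classifying space carries an oriented surface bundle with a section. Let $e$ denote the Euler class of the vertical tangent bundle along the section. Let $\kappa_i$ denote the fiber integral of the $(i+1)$st power of the vertical Euler class.

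\begin{proposition}\label{classes}
There are classes $e\in H^2(G;\Z)$ and $\kb_i\in H^{2i}(G;\Q)$, for $i\geq1$, that restrict to $e$ and $\kappa_i/n(U)$ on $\Aut^+(U)$ for every basic subgroup $U$.
\end{proposition}
\begin{proof}
For $e$, take the Euler class of the action on the circle, with the appropriate sign; see \cite[\S5.5]{fm}.

For $\kb_i$ we use the direct limit of Teichm\"uller spaces from \cite{bns}. Let $\cT(U)$ be the Teichm\"uller space of $U$. The hyperbolic metrics on the fibers of the universal curve over $\cT(U)$ give a Chern form $\omega$ for the vertical tangent bundle. Let $\theta_U$ be the fiber integral of $\omega^{i+1}$, divided by $n(U)$. This is a closed form on $\cT(U)$, natural under orientation-preserving isomorphisms.

An inclusion $V\leq U$ of basic subgroups induces a holomorphic map $\cT(U)\to\cT(V)$. The pullback of the universal curve of $V$ is a holomorphic covering of the universal curve of $U$. This covering has degree $[U:V]$ and is a local isometry on fibers. Hence $\theta_V$ pulls back to $\theta_U$.

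The direct limit of the smooth singular chain complexes of the contractible manifolds $\cT(U)$ is a resolution of $\Z$ by $G$-modules. Integration of the forms $\theta_U$ is a $G$-invariant cocycle on this resolution. Pulling it back to a free resolution gives a class in $H^{2i}(G;\R)$, which restricts to $\kappa_i/n(U)$ by Chern--Weil theory. These restrictions are rational. We obtain $\kb_i$ by applying a $\Q$-linear retraction $\R\to\Q$ to the coefficients.
\end{proof}

Set
\[
E=B\SO(2)\times\prod_{i\geq1}K(\Q,2i),
\]
and fix a map $BG\to E$ representing the classes of Proposition \ref{classes}.

Let $P$ be a finite group and let $n\geq1$. Consider the groupoid whose objects are pairs $(U,\mu)$, where $U$ is a basic subgroup of level $n$ and $\mu:U\to P$ is an epimorphism. Its morphisms are the orientation-preserving isomorphisms commuting with the maps to $P$. We write $\cM(n,P)$ for both this groupoid and its classifying space. It is the moduli space of pointed closed surfaces of genus $n+1$ with a connected pointed $P$-cover. The {\em class} of $\mu$ is the image of the fundamental class of $U$ in $H_2(P;\Z)$.

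\begin{theorem}[Dunfield--Thurston {\cite[\S6]{dt}}]\label{orbits}
For each finite group $P$ and all sufficiently large $n$, taking classes is a bijection $\pi_0\cM(n,P)\to H_2(P;\Z)$.
\end{theorem}

Let $\MT$ be the Madsen--Tillmann spectrum, the Thom spectrum of the negative of the universal oriented plane bundle. We recall some standard facts about it; see \cite{mt,mw}. Its homotopy groups vanish below degree $-2$, and in degrees $-2,-1,0$ they are $\Z,0,\Z$. It follows that
\[
\pi_0(\MT\wedge BP_+)=\Z\oplus H_2(P;\Z).
\]
We normalize the first coordinate so that a surface of genus $n+1$ has coordinate $n$. Let $\Omega^\infty_n(\MT\wedge BP_+)$ be the union of the components with first coordinate $n$. The classes $\kappa_i$ come from rational cohomology classes of the spectrum $\MT$, so they are additive on its infinite loop space. Since $BP$ is rationally trivial, each component of $\Omega^\infty(\MT\wedge BP_+)$ has rational cohomology $\Q[\kappa_1,\kappa_2,\dotsc]$.

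Define
\[
X(n,P)=B\SO(2)\times\Omega^\infty_n(\MT\wedge BP_+).
\]
The total space of the surface bundle over $\cM(n,P)$ carries a principal $P$-bundle. The class $e$ and the Pontryagin--Thom construction therefore give a map $\alpha:\cM(n,P)\to X(n,P)$. The identity of $B\SO(2)$ and the classes $\kappa_i/n$ give a map $\epsilon:X(n,P)\to E$. On each component, $\epsilon$ is a rational homology isomorphism. By Proposition \ref{classes}, the map $\epsilon\circ\alpha$ is homotopic to the composite $\cM(n,P)\to BG\to E$.

\begin{theorem}\label{stable}
Fix a finite group $P$ and an integer $t$. For all sufficiently large $n$, the map $\alpha:\cM(n,P)\to X(n,P)$ is an isomorphism on integral homology in degrees at most $t$.
\end{theorem}
\begin{proof}
This is a combination of known results. Let $\cM^1(n,P)$ be the circle bundle over $\cM(n,P)$ with Euler class $e$. Its components are the classifying spaces of the stabilizers of the epimorphisms $\mu$ in the mapping class group of a surface of genus $n+1$ with one boundary component. Gluing on a handle with a trivial $P$-cover defines a map $\cM^1(n,P)\to\cM^1(n+1,P)$.

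For large $n$ this map is bijective on components, by Theorem \ref{orbits}. Putman \cite[Theorem C]{putman} proved that on each component it induces an isomorphism on $H_j(-;\Z)$ once $n$ is large in terms of $j$ and $|P|$. Galatius and Randal-Williams \cite[Theorem 1.5]{grw} proved that the Pontryagin--Thom map
\[
\hocolim_{n\to\infty}\cM^1(n,P)\longrightarrow\Omega_0^\infty(\MT\wedge BP_+)
\]
is a homology isomorphism. Here we apply their theorem in dimension two to the tangential structure $B\SO(2)\times BP\to BO(2)$. Its connectivity hypothesis says that the surfaces are connected and that $\mu$ is surjective.

Consequently $\cM^1(n,P)\to\Omega^\infty_n(\MT\wedge BP_+)$ is a homology isomorphism in a range of degrees tending to infinity with $n$. This is the map on total spaces of circle bundles that covers $\alpha$. The relative Gysin sequence and induction on the degree give the same conclusion for $\alpha$.
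\end{proof}

Suppose that $N\leq P$ is a subgroup and $f:N\to P'$ is an epimorphism. Put $n'=n[P:N]$. There is a functor
\[
\cM(n,P)\to\cM(n',P'),\qquad (U,\mu)\mapsto(\mu^{-1}(N),f\circ\mu).
\]
There is also a map $X(n,P)\to X(n',P')$. It is the identity on $B\SO(2)$, and on the second factor it is induced by the transfer $\Sigma^\infty BP_+\to\Sigma^\infty BN_+$ followed by $Bf$.

\begin{lemma}\label{natural}
Up to homotopy, these maps are compatible with composition and commute with $\alpha$ and $\epsilon$.
\end{lemma}
\begin{proof}
Transfers are transitive and commute with pullback of coverings. This gives compatibility with composition.

The surface bundle for $(\mu^{-1}(N),f\circ\mu)$ is the covering of the surface bundle for $(U,\mu)$ pulled back from $BN\to BP$. The tangent planes along the two sections agree. The Pontryagin--Thom construction for a composite of bundles is the composite of the two constructions, and for a finite covering it is the transfer. This proves the claim for $\alpha$.

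Rationally the transfer is multiplication by $[P:N]$. It therefore pulls $\kappa_i/n'$ back to $\kappa_i/n$, which proves the claim for $\epsilon$.
\end{proof}

For a poset $\cL$, let $\Int(\cL)$ be the poset of its closed intervals, ordered by inclusion. The realization of $\Int(\cL)$ is a subdivision of that of $\cL$; see \cite{walker}. We will use the following consequence.

\begin{lemma}\label{suspension}
Suppose $\cL$ has a least element $\hat0$ and a greatest element $\hat1\neq\hat0$. Then the poset of proper closed intervals of $\cL$ is homotopy equivalent to the suspension of $\cL\setminus\{\hat0,\hat1\}$.
\end{lemma}
\begin{proof}
It is the union of the contractible subcomplexes $\Int(\cL\setminus\{\hat0\})$ and $\Int(\cL\setminus\{\hat1\})$, whose intersection is $\Int(\cL\setminus\{\hat0,\hat1\})$.
\end{proof}

Finally, a {\em coefficient system} on a small category $\cQ$ is a covariant functor $\Phi$ from $\cQ$ to abelian groups. It is {\em local} if it sends every morphism to an isomorphism. The homology $H_*(\cQ;\Phi)$ is computed from the chain groups $\bigoplus_{x_0\to\dots\to x_s}\Phi(x_0)$. An endofunctor $J$ and a natural map $\varphi:\Phi\to\Phi\circ J$ induce an endomorphism of $H_*(\cQ;\Phi)$. If $\nu:J\to J'$ is a natural transformation, then $(J,\varphi)$ and $(J',\Phi(\nu)\circ\varphi)$ induce the same endomorphism, by the usual prism homotopy.

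\section{A model for the classifying space}\label{modelsec}

Call a finite group {\em completely reducible} if it is a direct product of simple groups, abelian or not. The number of factors is its {\em length}. Subnormal subgroups of a completely reducible group are normal. Normal subgroups and quotients of such a group are again completely reducible.

Define a category $\cQ$ as follows. An object is a pair $(n,P)$, where $n\geq1$ is an integer, called the {\em level}, and $P$ is a completely reducible group. A morphism $(n,P)\to(n',P')$ is a pair $(N,f)$, where $N\lhd P$ satisfies $n'=n[P:N]$ and $f:N\to P'$ is an epimorphism. The composite of $(N,f)$ followed by $(N',f')$ is $(f^{-1}(N'),f'\circ f)$. We tacitly replace $\cQ$ by an equivalent small category.

For $\cF\subseteq\cS$ and $n_0\geq1$, let $\cQ(\cF,n_0)$ be the full subcategory on the objects of level at least $n_0$ whose simple factors lie in $\cF$. A morphism with source in this subcategory also has its target there.

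For a prime $p$, put $C=\Z/p\Z$ and define endofunctors of $\cQ$ by
\begin{align*}
J_p(n,P)&=(n,P\times C),& J_p(N,f)&=(N\times C,f\times\id),\\
T_p(n,P)&=(pn,P),& T_p(N,f)&=(N,f).
\end{align*}
The projection $P\times C\to P$ and the subgroup $P\times1\leq P\times C$ define natural transformations
\begin{equation}\label{zigzag}
\id\xleftarrow{\ \nu\ }J_p\xrightarrow{\ \nu'\ }T_p .
\end{equation}
If $C\in\cF$, all three functors preserve $\cQ(\cF,n_0)$.

\begin{lemma}\label{Qtype}
There is a homotopy equivalence $B\cQ\simeq BA\times W$. If $\cF$ contains a cyclic group, the inclusion $\cQ(\cF,n_0)\to\cQ(\cF,1)$ is a homotopy equivalence.
\end{lemma}
\begin{proof}
Suppose $\Z/p\Z\in\cF$. A power of $T_p$ maps $\cQ(\cF,1)$ into $\cQ(\cF,n_0)$. By (\ref{zigzag}) it is homotopic to the identity on both categories. This proves the second statement.

Let $\cQ_0$ be defined like $\cQ$, but without levels. A completely reducible group is canonically the product of its isotypic components, and its normal subgroups split accordingly. Hence $\cQ_0$ is the union of the finite products of its subcategories $\cQ_S$, where $\cQ_S$ consists of the powers of the simple group $S$.

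For $S=\Z/p\Z$, the category $\cQ_S$ is opposite to Quillen's $Q$-construction on finite-dimensional $\F_p$-vector spaces. Thus $B\cQ_S\simeq\Omega^\infty\Sigma\bK(\F_p)$ by \cite{q1}.

Now let $S$ be nonabelian. Consider the simplicial groupoid whose $j$-simplices are powers of $S$ filtered by normal subgroups in $j$ steps. By edgewise subdivision, its realization is homotopy equivalent to $B\cQ_S$; see \cite[\S1.9]{wald}. Each such filtration splits uniquely. The simplicial groupoid is therefore the bar construction on the symmetric monoidal groupoid of powers of $S$. We have $\Aut(S^m)=\Aut(S)\wr\mathrm{Sym}(m)$, so the Barratt--Priddy--Quillen--Segal theorem \cite{segal} gives $B\cQ_S\simeq\Omega^\infty\Sigma\Sigma^\infty B\Aut(S)_+$.

Altogether $B\cQ_0\simeq\Omega^\infty\Sigma\bK$, with fundamental group $\Z^{(\cS)}$. The generator $S$ is the loop formed by the two morphisms from $S$ to the trivial group, for which $[S:N]$ is $1$ and $|S|$ respectively.

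Let $\cQ^{\mathrm{rat}}$ be defined like $\cQ$, but with levels in $\Q_{>0}$. Then $B\cQ^{\mathrm{rat}}\to B\cQ_0$ is a covering with fiber $\Q_{>0}$, on which $S$ acts by multiplication by $|S|^{\pm1}$, with a sign independent of $S$. It is thus the connected covering with fundamental group $A$. A connected infinite loop space with free abelian fundamental group $A$ is equivalent to the product of $BA$ and its universal cover. Hence $B\cQ^{\mathrm{rat}}\simeq BA\times W$.

Any finite subcomplex of $B\cQ^{\mathrm{rat}}$ is carried into $B\cQ$ by a composite of functors $T_p$. The homotopies (\ref{zigzag}) preserve $B\cQ$. So $B\cQ\to B\cQ^{\mathrm{rat}}$ is a homotopy equivalence.
\end{proof}

The next lemma is a form of Quillen's rank filtration \cite{q2}.

\begin{lemma}\label{length}
Let $\Psi\to\Phi$ be a map of coefficient systems on $\cQ(\cF,n_0)$ that is an isomorphism on all objects of length at most $s+1$. Then it induces an isomorphism on $H_s$.
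\end{lemma}
\begin{proof}
By considering the kernel and cokernel, it suffices to prove the following: if a system $\Theta$ vanishes on all objects of length less than $l$, where $l\geq1$, then its homology vanishes in degrees less than $l$.

Morphisms do not increase length, and those that preserve length are isomorphisms. So $\Theta$ has an increasing exhaustive filtration whose quotients are direct sums of systems supported on a single isomorphism class. Such a system is determined by an object $x=(n,P)$, of some length $j\geq l$, and a module over $\Aut(x)$. After taking a free resolution, we may assume that the module is $\Z[\Aut(x)]$.

The system is then the quotient of $\Z[\mathrm{Hom}(x,-)]$ by the subsystem spanned by the non-isomorphisms. Let $\cL$ be the lattice of normal subgroups of $P$. The category of objects under $x$ is equivalent to the opposite of $\Int(\cL)$, by $(N,f)\mapsto[\ker f,N]$. Hence the homology in question is that of the contractible poset $\Int(\cL)$ relative to its subposet of proper intervals.

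The lattice $\cL$ is a product of a Boolean lattice and lattices of subspaces, so it is a geometric lattice of rank $j$. By Folkman's theorem \cite{folkman}, the reduced homology of $\cL\setminus\{\hat0,\hat1\}$ is concentrated in degree $j-2$. By Lemma \ref{suspension}, the relative homology is concentrated in degree $j$.
\end{proof}

We now relate $\cQ$ to $G$. Let $\cB(\cF,n_0)$ be the set of basic subgroups of level at least $n_0$. Order it by writing $V\preceq U$ when there is a finite subnormal series from $V$ to $U$ with all factors in $\cF$. By the Jordan--H\"older theorem, the interval $[V,U]$ consists of all subnormal subgroups of $U$ that contain $V$. Let
\[
\cP(\cF,n_0)\subseteq\Int(\cB(\cF,n_0))
\]
consist of the intervals $[V,U]$ for which $V\lhd U$ and $U/V$ is completely reducible. This subposet is closed under passing to subintervals.

Let $\cC(\cF,n_0)$ be the category whose objects are the elements of $\cP(\cF,n_0)$. A morphism $[V,U]\to[V',U']$ is an element $g\in G$ such that
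\[
[V',U']\subseteq[gVg^{-1},gUg^{-1}].
\]
Its classifying space is the Borel construction for the action of $G$ on $\cP(\cF,n_0)$. Put $\cC=\cC(\cS,1)$.

\begin{proposition}\label{model}
The natural map $B\cC\to BG$ is a homotopy equivalence. If $\cF$ contains a cyclic group, so is the inclusion $\cC(\cF,n_0)\to\cC(\cF,1)$.
\end{proposition}
\begin{proof}
We first show that $\cP(\cF,n_0)\to\Int(\cB(\cF,n_0))$ is a homotopy equivalence. Adjoin the missing intervals in order of increasing index $[U:V]$. When $[V,U]$ is adjoined, its link is its poset of proper subintervals. By Lemma \ref{suspension}, it suffices to show that the open interval $(V,U)$ is contractible.

Let $R$ be the intersection of the maximal proper normal subgroups of $U$ that contain $V$. Then $U/R$ is completely reducible, so $R\neq V$ and $R\in(V,U)$. Each $H\in(V,U)$ lies in one of these maximal normal subgroups. Therefore $HR$ is a proper subnormal subgroup of $U$. The inequalities $H\preceq HR\succeq R$ contract $(V,U)$.

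Next suppose $V_1\preceq U$ and $V_2\preceq U$. Intersect a series from $V_2$ to $U$ with $V_1$. The resulting factors are subnormal subgroups of the original simple factors, so $V_1\cap V_2\preceq V_1$. Likewise $V_1\cap V_2\preceq V_2$. It follows that each component of $\cB(\cF,n_0)$ is directed downward, and hence contractible.

By Lemma \ref{basic}(1), the poset $\cB(\cS,1)$ is connected. Thus $\cP(\cS,1)$ is contractible, which proves the first statement. If $\cF$ contains a cyclic group, each component of $\cB(\cF,1)$ contains subgroups of arbitrarily large level. It therefore contains exactly one component of $\cB(\cF,n_0)$. So $\cP(\cF,n_0)\to\cP(\cF,1)$ is a $G$-map and a homotopy equivalence. Passing to Borel constructions proves the second statement.
\end{proof}

Define a functor
\[
F:\cC(\cF,n_0)\to\cQ(\cF,n_0),\qquad F([V,U])=(n(U),U/V).
\]
A morphism $g:[V,U]\to[V',U']$ is sent to the subgroup $g^{-1}U'g/V$ together with the map onto $U'/V'$ induced by conjugation by $g$.

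\begin{lemma}\label{fiber}
For each object $x=(n,P)$ of $\cQ(\cF,n_0)$, the comma category $F/x$ is homotopy equivalent to $\cM(n,P)$. Morphisms of $\cQ(\cF,n_0)$ induce the maps of Lemma \ref{natural}.
\end{lemma}
\begin{proof}
An object of $F/x$ is an interval $[V,U]$ together with a morphism $(N,f)$ from $(n(U),U/V)$ to $x$. By Lemma \ref{basic}(2), the objects for which $(N,f)$ is an isomorphism form a full subcategory isomorphic to $\cM(n,P)$. Send a general object to the preimage of $N$ in $U$, with the epimorphism to $P$ induced by $f$. This functor is left adjoint to the inclusion of $\cM(n,P)$, so both are homotopy equivalences. The second statement follows from the formula for the adjoint.
\end{proof}

\section{Proof of main theorem}\label{mainproofsec}

The map $B\cC\to BG\to E$ and the functor $F$ give a map
\begin{equation}\label{themap}
B\cC\longrightarrow E\times B\cQ .
\end{equation}
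By Proposition \ref{model} and Lemma \ref{Qtype}, it has the source and target required in Theorem \ref{mainthm}. We must prove that it is acyclic.

Let $k$ be $\Q$ or a prime field $\F_\ell$, and let $L$ be a local system of $k$-vector spaces on $\cQ$. Tensor products in this section are over $k$. By Lemma \ref{natural}, for each $t$ there are coefficient systems
\[
\Psi_t(x)=H_t(\cM(x);k),\qquad \Phi_t(x)=H_t(X(x);k)
\]
on $\cQ$, and natural maps
\[
\Psi_t\xrightarrow{\ \alpha_*\ }\Phi_t\xrightarrow{\ \epsilon_*\ }H_t(E;k),
\]
where the last system is constant. The map $\epsilon_*$ is surjective. For $k=\Q$, it is an isomorphism on each component of $X(x)$. For $k=\F_\ell$, we have $H_*(E;k)=H_*(B\SO(2);k)$, because the spaces $K(\Q,2i)$ have the mod $\ell$ homology of a point. Let $\overline\Phi_t$ be the kernel of $\epsilon_*$.

Call $\cF\subseteq\cS$ {\em admissible} if it has the following properties: it is finite and nonempty; it contains $\Z/p\Z$ for every prime $p$ dividing the order of one of its members; and it contains $\Z/\ell\Z$ if $k=\F_\ell$. Every finite subset of $\cS$ lies in an admissible set.

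For $m\geq1$, let
\[
[m]:X(n,P)\to X(mn,P)
\]
be the identity on $B\SO(2)$ and multiplication by $m$ on the infinite loop space. Since the classes $\kappa_i$ are additive, $\epsilon\circ[m]\simeq\epsilon$.

\begin{lemma}\label{kill}
Let $\cF$ be admissible, let $x=(n,P)$ be an object of $\cQ(\cF,1)$, and let $t\geq0$. There is a product $m$ of primes $p$ with $\Z/p\Z\in\cF$ such that $[m]_*$ vanishes on $\overline\Phi_t(x)$.
\end{lemma}
\begin{proof}
Put $h=|H_2(P;\Z)|$. Every prime dividing $h$ divides $|P|$. The map $[h]$ sends all of $X(n,P)$ into a single component of $X(hn,P)$. If $k=\Q$, then $\epsilon_*$ is injective on the homology of that component, so we may take $m=h$.

Suppose $k=\F_\ell$, and choose $j$ with $\ell^j>t$. Let $H$ be the mod $\ell$ homology of the identity component of $\Omega^\infty(\MT\wedge BP_+)$. It is a connected Hopf algebra. Multiplication by $\ell^j$ induces on $H$ the $\ell^j$th convolution power of the identity map. Write $\id=1+u$ in the convolution algebra, where $u$ vanishes in degree zero. Then $u^i$ vanishes in degrees less than $i$. Hence
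\[
(1+u)^{\ell^j}=1+u^{\ell^j}=1
\]
in degrees at most $t$. In other words, multiplication by $\ell^j$ kills the reduced homology of the identity component in those degrees. By translation, the same holds on every component.

Take $m=h\ell^j$. In degrees at most $t$, the map induced by multiplication by $m$ on $H_*(\Omega^\infty_n(\MT\wedge BP_+);k)$ factors through the augmentation. By the K\"unneth formula, $[m]_*$ factors on $\Phi_t(x)$ through $H_t(B\SO(2);k)=H_t(E;k)$.
\end{proof}

\begin{proposition}\label{vanish}
If $\cF$ is admissible, then $H_*(\cQ(\cF,n_0);\overline\Phi_t\otimes L)=0$ for all $n_0$ and $t$.
\end{proposition}
\begin{proof}
Let $C=\Z/p\Z$ belong to $\cF$. The inclusion $P\to P\times C$ induces a map $X(n,P)\to X(n,P\times C)$ commuting with $\epsilon$. These maps commute with those induced by epimorphisms. They also commute with transfers, because the covering $BN\to BP$ is the pullback of $B(N\times C)\to B(P\times C)$. We obtain a natural map
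\[
\iota:\overline\Phi_t\to\overline\Phi_t\circ J_p .
\]

Now compose $\iota$ with the two transformations in (\ref{zigzag}). The transformation $\nu$ acts by the projection $P\times C\to P$, so
\[
\overline\Phi_t(\nu)\circ\iota=\id .
\]
The transformation $\nu'$ acts by the transfer for $P\times1\leq P\times C$. The pullback of this covering to $BP$ is a disjoint union of $p$ copies of $BP$. Each copy maps to $B(P\times1)$ by the identity, since $C$ is central. Hence
\[
\overline\Phi_t(\nu')\circ\iota=[p]_* .
\]

Apply the prism homotopy to the pair $(J_p,\iota\otimes L(\nu)^{-1})$, once along $\nu$ and once along $\nu'$. We find that the pair
\[
\tau_p=\left(T_p,\ [p]_*\otimes L(\nu')L(\nu)^{-1}\right)
\]
induces the identity on $H_*(\cQ(\cF,n_0);\overline\Phi_t\otimes L)$.

Any cycle involves only finitely many objects. By Lemma \ref{kill}, some composite of the chain maps $\tau_p$ sends it to zero. That composite induces the identity on homology, so the cycle is a boundary.
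\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm}]
Fix $k$ and $L$ as above, an admissible set $\cF$, and a degree $r$. Only finitely many completely reducible groups of length at most $r+2$ have all their factors in $\cF$. By Theorem \ref{stable}, we can choose $n_0$ so that $\Psi_t\to\Phi_t$ is an isomorphism for all $t\leq r+1$ on every object of $\cQ(\cF,n_0)$ of length at most $r+2$.

The space $B\cC(\cF,n_0)$ is the homotopy colimit of the spaces $B(F/x)$ over $x\in\cQ(\cF,n_0)$. The restriction
\begin{equation}\label{restricted}
B\cC(\cF,n_0)\longrightarrow E\times B\cQ(\cF,n_0)
\end{equation}
of (\ref{themap}) is induced by a map from this diagram to the constant diagram $E$. It therefore gives a map of the spectral sequences of the two homotopy colimits, with coefficients in $L$. By Lemma \ref{fiber}, on $E^2_{s,t}$ this map is the composite
\begin{align*}
H_s(\cQ(\cF,n_0);\Psi_t\otimes L)&\to H_s(\cQ(\cF,n_0);\Phi_t\otimes L)\\
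&\to H_s(\cQ(\cF,n_0);H_t(E;k)\otimes L).
\end{align*}
The first arrow is an isomorphism for $s,t\leq r+1$, by Lemma \ref{length}. The second is always an isomorphism, by Proposition \ref{vanish}. Hence (\ref{restricted}) is an isomorphism on $H_r(-;L)$.

By Lemma \ref{Qtype} and Proposition \ref{model}, the same is true of
\[
B\cC(\cF,1)\longrightarrow E\times B\cQ(\cF,1).
\]
The map (\ref{themap}) is the directed union of these maps over all admissible $\cF$. So it too is an isomorphism on $H_r(-;L)$, for every $r$.

The target of (\ref{themap}) has fundamental group $A$. Taking $L=k[A]$ for $k=\Q$ and for every $k=\F_\ell$, we conclude from the universal coefficient theorem that (\ref{themap}) is an isomorphism on homology with coefficients in $\Z[A]$. This is equivalent to acyclicity; see \cite{hh}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{maincor}]
An acyclic map induces a surjection on fundamental groups with perfect kernel. Since $A$ is abelian, the kernel of $G\to A$ is $G'$. Pulling back to the universal cover of the target gives an integral homology isomorphism $BG'\to E\times W$.

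For $j\geq1$, the groups $K_j(\F_p)$ are finite \cite{q0}, as are the groups $\pi_j^s(B\Aut(S)_+)$. So $W$ is rationally trivial, and the first two formulas follow. By the Hurewicz theorem, $H_2(G';\Z)=\pi_2(E\times W)$. The third formula now follows from (\ref{piW}), because $K_1(\F_p)=\F_p^*$ and
\[
\pi_1^s(B\Aut(S)_+)=\Z/2\Z\oplus\Aut(S)^{\mathrm{ab}}=\Z/2\Z\oplus\Out(S)^{\mathrm{ab}}.\qedhere
\]
\end{proof}

\section{Normal subgroups of the commensurator}\label{normalsec}

Let $M$ be the subgroup of $G$ generated by the groups $\Aut^+(U)$, where $U$ ranges over the basic subgroups. It is normal in $G$ and contains every basic subgroup. To prove Theorem \ref{normalthm}, we show that $M$ is simple and that $G/M$ is abelian.

\begin{lemma}\label{simple}
Every nontrivial subgroup $H\leq G$ normalized by $M$ contains $M$.
\end{lemma}
\begin{proof}
Take a nontrivial $g\in H$ and a finite-index subgroup $\Gamma_1\leq\Gamma$ with $g\Gamma_1g^{-1}\leq\Gamma$. By Lemma \ref{basic}(2), $g$ does not centralize $\Gamma_1$. So $H\cap\Gamma$ contains a nontrivial commutator $w=[g,\gamma]$ with $\gamma\in\Gamma_1$.

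By Scott's theorem \cite{scott}, there is a finite-index subgroup $U\leq\Gamma$ in which $w$ is represented by a simple closed curve. If this curve separates, pass to a double cover that is nontrivial on both sides of it. We may thus assume that the curve is nonseparating. The group $\Aut^+(U)$ is transitive on the elements of $U$ represented by nonseparating simple closed curves, and these elements generate $U$. Hence $U\leq H$.

Let $U_0$ be any basic subgroup. Choose a finite-index characteristic subgroup $V$ of $U_0$ that is properly contained in $U\cap U_0$. Then $V$ has genus at least three. The group $H\cap\Aut^+(V)$ is normal in $\Aut^+(V)$ and contains $U\cap U_0$. Its image in the mapping class group $\Out^+(V)$ therefore contains a nontrivial deck transformation. This has no fixed points, so it is not a hyperelliptic involution.

Lanier and Margalit \cite[Theorem 1.1]{lm} proved that in genus at least three, every nontrivial periodic mapping class other than a hyperelliptic involution normally generates the mapping class group. Since also $V\leq H$, we get $H\geq\Aut^+(V)\geq\Aut^+(U_0)$.
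\end{proof}

If $V$ is a subnormal subgroup of finite index in $U$, let $c(U,V)\in\Z^{(\cS)}$ count the composition factors between $V$ and $U$. For a basic subgroup $U$, choose $V$ subnormal of finite index in both $\Gamma$ and $U$, and set
\[
\lambda(U)=c(\Gamma,V)-c(U,V).
\]
By the Jordan--H\"older theorem this is independent of $V$, and
\[
\lambda(gUg^{-1})=\lambda(g\Gamma g^{-1})+\lambda(U)
\]
for $g\in G$. Hence $d(g)=\lambda(g\Gamma g^{-1})$ defines a homomorphism $d:G\to\Z^{(\cS)}$. This is Le Boudec's homomorphism \cite{leboudec}.

\begin{lemma}\label{kernel}
The kernel of $d$ is contained in $M$.
\end{lemma}
\begin{proof}
Write $\langle U\rangle$ for the $M$-conjugacy class of a basic subgroup $U$. Let $O_n$ be the set of these classes of level $n$. By Lemma \ref{basic}(2), the group $G/M$ acts freely and transitively on $O_n$.

Every finite simple group $S$ is generated by two elements, so it is a quotient of every basic subgroup.

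\bold{Claim:} If $V\lhd U$ and $U/V\cong S$, then $\langle V\rangle$ depends only on $\langle U\rangle$ and $S$.

\medskip
Whenever the claim holds for $S$, it defines maps $t_S:O_n\to O_{n|S|}$. These commute with the action of $G/M$, so they are bijections.

\bold{Proof of Claim:} For $S=\Z/p\Z$, the claim follows from the transitivity of $\Sp_{2g}(\Z)$ on the hyperplanes of $\F_p^{2g}$.

Let $S$ be nonabelian, and let $V,V'\lhd U$ both have quotient $S$. Choose $N\lhd U$ with $U/N$ cyclic of order $m$, where $m$ is a large multiple of $|S|$. Both epimorphisms $U\to S$ remain surjective on $N$. Restricting to $N$ multiplies their classes in $H_2(S;\Z)$ by $m$, so the restrictions have class zero. Theorem \ref{orbits} gives $\langle N\cap V\rangle=\langle N\cap V'\rangle$.

The quotients $V/(N\cap V)$ and $V'/(N\cap V')$ are cyclic of order $m$. So $\langle N\cap V\rangle$ and $\langle N\cap V'\rangle$ are the images of $\langle V\rangle$ and $\langle V'\rangle$ under the same composite of bijections $t_{\Z/p\Z}$. Hence $\langle V\rangle=\langle V'\rangle$, which proves the claim.

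\medskip
Suppose $V,V'\lhd U$ have non-isomorphic simple quotients $S$ and $S'$. Then $U/(V\cap V')\cong S\times S'$, so
\[
t_St_{S'}\langle U\rangle=\langle V\cap V'\rangle=t_{S'}t_S\langle U\rangle .
\]
Thus the maps $t_S$ commute. It follows that for $V$ subnormal of finite index in $U$, the class $\langle V\rangle$ is the image of $\langle U\rangle$ under a bijection depending only on $n(U)$ and $c(U,V)$.

Now let $d(g)=0$. Choose $V$ subnormal of finite index in both $\Gamma$ and $g\Gamma g^{-1}$. Then $c(\Gamma,V)=c(g\Gamma g^{-1},V)$. One bijection therefore sends both $\langle\Gamma\rangle$ and $\langle g\Gamma g^{-1}\rangle$ to $\langle V\rangle$, so these two classes are equal. Since $G/M$ acts freely on $O_1$, we conclude that $g\in M$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{normalthm}]
By Lemma \ref{simple}, the group $M$ is simple and lies in every nontrivial normal subgroup of $G$. In particular $M\leq G'$. By Lemma \ref{kernel}, we have $G'\leq\ker(d)\leq M$. Hence $G'=M$.
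\end{proof}

\end{document}
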